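\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}

\title[The Hasse principle for forms representing forms]
{Forms representing forms:\\ the Hasse principle near the Fano threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\def\B#1{\mathbf{#1}}
\def\C#1{\mathcal{#1}}
\def\F#1{\mathfrak{#1}}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\CC{\mathbb C}
\def\E{\mathbb E}
\def\D{\,\mathrm{d}}
\def\bpsi{\bm{\psi}}

\begin{document}

\begin{abstract}
We consider representations of $R$ forms of degree $d\ge 3$ in $m$ variables by $R$ sufficiently non-singular forms in $s$ variables. Under a natural non-degeneracy condition on the representations, we prove the Hasse principle and weak approximation over $\Q$ when $s\ge (1+O_d(1/m))Rm^{d-1}/(d-1)!$. The leading constant is best possible for such representations, and it is $d$ times smaller than what the Hardy--Littlewood formula for linear spaces requires. Twice as many variables suffice for all non-singular representations, and three times as many for the integral Hasse principle.
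\end{abstract}

\maketitle

\section{Introduction}

Whether one rational quadratic form represents another is decided by local conditions. In higher degree, statements of this kind have mostly been obtained by counting solutions with the circle method. The purpose of this paper is to show that the Hasse principle persists well beyond the range in which the usual counting formula can be true.

Let $F^{(1)},\ldots,F^{(R)}\in\Z[x_1,\ldots,x_s]$ and $\psi^{(1)},\ldots,\psi^{(R)}\in\Z[t_1,\ldots,t_m]$ be forms of degree $d\ge3$. A \emph{representation} of $\bpsi$ by $\B F$ is a matrix $X=(\B x_1,\ldots,\B x_m)$ for which
\begin{equation}\label{rep}
 F^{(\rho)}(t_1\B x_1+\ldots+t_m\B x_m)=\psi^{(\rho)}(t_1,\ldots,t_m)\qquad(1\le\rho\le R)
\end{equation}
identically in $\B t$. Put
\[
 r=\binom{m+d-1}{d},\qquad u=R\binom{m+d-2}{d-1}=\frac{Rm^{d-1}}{(d-1)!}+O_d(Rm^{d-2}).
\]
Then \eqref{rep} consists of $Rr$ equations, and $X$ is \emph{non-singular} if their Jacobian has rank $Rr$ at $X$. Throughout, $V$ is the singular locus in the sense of Birch \cite{birch}, that is, the set of $\B x\in\CC^s$ at which the gradients $\nabla F^{(\rho)}(\B x)$ are linearly dependent.

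Brandes \cite{FRF} showed that the number of integral representations with entries in $[-P,P]$ is
\begin{equation}\label{HL}
 \Big(\chi_\infty\prod_p\chi_p+o(1)\Big)P^{ms-Rrd}
\end{equation}
when $s-\dim V>3\cdot2^{d-1}(d-1)R(Rr+1)$, and thereby obtained a Hasse principle for \eqref{rep}. In \cite{FRF2} she lowered the bound to $2^{d-1}(d-1)R(R+1)r$. Both bounds have order $R^2m^d$, whereas the discussion at the end of \cite{FRF} points to $Rm^{d-1}$. There is also a limit to what \eqref{HL} can deliver. For $\bpsi=\B 0$ the solutions with $\B x_m=\B 0$ show that it cannot hold with positive constants for both $m-1$ and $m$ unless $s\ge du$ (compare \cite[\S1]{disc}).

Our main result gains a factor $d$ over this limit. We call a representation $X$ \emph{free} if the linear map
\begin{equation}\label{J}
 J_X\colon\ \B z\longmapsto\big(\B z\cdot\nabla F^{(\rho)}(X\B t)\big)_{1\le\rho\le R}
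\end{equation}
is a surjection onto the $u$-dimensional space of $R$-tuples of forms of degree $d-1$ in $\B t$. This extends the usual notion of a free line. A free representation is non-singular and has rank $m$, so for $\bpsi=\B 0$ it spans a genuine $m$-dimensional linear space on the variety $\B F=\B 0$.

\begin{thm}\label{free}
For every $d\ge3$ there is a constant $C=C(d)$ with the following property. Let $R,m\ge1$, and suppose that
\begin{equation}\label{hyp}
 s-\dim V\ge u+CRm^{d-2}.
\end{equation}
Then for every $\bpsi$ the free representations form a non-empty, smooth, geometrically irreducible variety which satisfies the Hasse principle and weak approximation over $\Q$. It has points over $\Q_p$ for all $p>p_0(d,R,m)$.
\end{thm}

The term $u$ cannot be reduced, since no free representation exists when $s<u$. There is a deeper reason too. For general $\B F$, the variety of $m$-dimensional linear spaces on $\B F=\B 0$ has canonical bundle $\C O(s_0-s)$, where
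\begin{equation}\label{fano}
 s_0=R\binom{m+d-1}{d-1}=u+O_d(Rm^{d-2})
\end{equation}
(see \cite{DM}). It is therefore Fano for $s>s_0$ and of general type for $s<s_0$. In the latter case, if it has positive dimension and points everywhere locally, weak approximation would contradict the Bombieri--Lang conjecture.

At the cost of a factor $2$ we can dispense with freeness, and at the cost of a factor $3$ we obtain integral solutions. Neither factor depends on $d$.

\begin{thm}\label{smooth}
Suppose that \eqref{hyp} holds and that $s-\dim V\ge2u$. Then the variety of non-singular representations of $\bpsi$ by $\B F$ satisfies the Hasse principle and weak approximation over $\Q$.
\end{thm}

\begin{thm}\label{integral}
Suppose that $s-\dim V\ge3u+CRm^{d-2}$, where $C=C(d)$ is sufficiently large. Assume that $\bpsi$ has a non-singular representation $X_p$ over $\Z_p$ for every prime $p$, and that $\B 0$ has a non-singular representation over $\R$. Then \eqref{rep} has integral solutions, and they can be chosen arbitrarily close to any finite number of the $X_p$.
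\end{thm}

The local hypotheses in Theorem \ref{integral} are the standard ones which make the constant in \eqref{HL} positive. The theorem thus gives the Hasse principle of \cite{FRF} with $O_d(Rm^{d-1})$ variables in place of $O_d(R^2m^d)$, and for $d\ge4$ and large $m$ it also passes the limit $du$. Our constant $C$ is large, so for small $Rm$ the bounds of \cite{FRF2} remain better.

We construct the vectors $\B x_k$ one after another. This is a classical way of finding linear spaces; see \cite{DW} for cubic forms, and \cite{lines,BCR} for recent work on lines. Once $\B x_1,\ldots,\B x_{m-1}$ are fixed, $\B x_m$ must satisfy $u$ equations, all but $O(Rm^{d-2})$ of which are linear and cost only one variable each. Two difficulties remain. First, the other equations must stay highly non-singular on a linear space that is much smaller than the ambient one. Here we use generic smoothness, as Starr \cite{starr} did for flags of linear spaces. Secondly, we must solve $N$ equations of differing degrees in $O_d(N)$ variables. The bounds of Browning and Heath-Brown \cite{BHB} are quadratic in $N$, while the linear bounds of Rydin Myerson \cite{RM2,RM3} concern equations of equal degree. In Sections \ref{multi}--\ref{arcs} we therefore develop his repulsion principle relative to the equations of lower degree.

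\section{Notation and setting}\label{notation}

We write $e(x)=e^{2\pi ix}$, and use $|\cdot|$ for the maximum norm, $\|\cdot\|$ for the Euclidean norm and $1[\cdot]$ for an indicator function. The letter $c$ denotes a positive constant that depends only on $d$ and may change between occurrences.

Until the end of Section \ref{arcs}, $\B f$ is a system of $N\ge1$ polynomials in $n$ variables, with integral coefficients and with degrees between $2$ and $d$. Let $\B f_j$ be the tuple of those of degree $j$, let $N_j$ be their number, and put $D=\sum_j jN_j$. Leading forms are denoted by $\B f^\circ$. The \emph{rank} $K$ of the system is the codimension in $\CC^n$ of the locus where the Jacobian of $\B f^\circ$ has rank less than $N$. Implicit constants may depend on $\B f$.

\begin{prop}\label{mixed}
There is a constant $C_0=C_0(d)$ such that the following holds when $K\ge C_0N$. Let $\xi$ be a non-singular real zero of $\B f^\circ$, and for each prime $p$ let $\xi_p\in\Z_p^n$ be a non-singular zero of $\B f$. Let $\Sigma$ be a finite set of primes and let $\epsilon>0$.

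\textup{(a)} For all large $P$ there is a zero $x\in\Z^n$ of $\B f$ with $|x/P-\xi|<\epsilon$ and $|x-\xi_p|_p<\epsilon$ for $p\in\Sigma$.

\textup{(b)} Let $Z\subset\mathbb A^n_\Z$ be a closed subscheme such that $Z_\Q$ has codimension at least $D+2$. If $\xi_p$ lies outside $Z$ modulo $p$ for every $p\notin\Sigma$, then $x$ can be chosen to do the same.
\end{prop}

While proving this we always assume that $K/N$ is large enough in terms of $d$, and in terms of the exponent $\tau$ when one occurs.

For a polynomial $g$ of degree at most $j$ put $\Delta_zg(x)=g(x+z)-g(x)$, and let $g^{[j]}(z_1,\ldots,z_j)=\Delta_{z_1}\cdots\Delta_{z_j}g$ be the associated symmetric multilinear form. Write $\Phi_j=\B f_j^{[j]}$. For every non-zero $\gamma\in\CC^{N_j}$ one has
\begin{equation}\label{rank}
 \operatorname{codim}\{(z_1,\ldots,z_{j-1}):\gamma\cdot\Phi_j(z_1,\ldots,z_{j-1},\cdot)=0\}\ge K,
\end{equation}
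because this cone meets the diagonal in the singular locus of $\gamma\cdot\B f_j^\circ$.

We use the weights $\omega_P(x)=P^{-n}\exp(-\pi\|x\|^2/P^2)$, which satisfy
\begin{equation}\label{gauss}
 \omega_P(x)\,\omega_P(x+z)=\omega_{P/\sqrt2}(x+z/2)\,\omega_{\sqrt2P}(z).
\end{equation}
Let $\Lambda\subset\Z^n$ be a lattice of rank $l$, let $\Lambda^*$ be its dual in $\Lambda\otimes\R$, and let $\bar\eta$ be the orthogonal projection of $\eta\in\R^n$ to that space. By Poisson summation, for all $x_0\in\R^n$,
\begin{equation}\label{poisson}
\begin{split}
 \Big|\sum_{x\in\Lambda}\omega_P(x-x_0)e(\eta\cdot x)\Big|
 &\le\sum_{x\in\Lambda}\omega_P(x)e(\eta\cdot x)\\
 &=\frac{P^{l-n}}{\det\Lambda}\sum_{\lambda\in\Lambda^*}\exp(-\pi P^2\|\lambda-\bar\eta\|^2).
\end{split}
\end{equation}

The multilinear systems produced by differencing are conveniently indexed by hypergraphs. Take a set of at most $2d$ vertices. Each vertex $v$ carries a variable $z_v\in\Z^n$ and a width $P_v$, which is a fixed positive multiple of a parameter $P\ge1$. Implicit constants may depend on these multiples. We write $\E_A$ for summation over the $z_v$ with $v\in A$ against the weights $\omega_{P_v}(z_v)$, and $\E$ for summation over all variables. Note that $\E_A1\asymp1$. An \emph{edge} is a set $E$ of vertices with $N_{|E|}>0$, and a \emph{hypergraph} $\C H$ is a set of edges. Put
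\[
 \Phi_E=\Phi_{|E|}\big((z_v)_{v\in E}\big),\qquad
 \Pi_E=\prod_{v\in E}P_v^{N_{|E|}},\qquad
 \nu_{\C H}=\prod_{E\in\C H}\Pi_E\,1[\Phi_E=0],
\]
and define
\[
 L_{\C H,E}(\alpha)=\E\,\nu_{\C H}\,e(\alpha\cdot\Phi_E).
\]
Integrals over frequencies such as $\alpha$ are taken over the unit cube unless stated otherwise.

When all other variables are fixed, $\nu_{\C H}$ confines $z_v$ to a lattice. By \eqref{poisson}, the sum over any one $z_v$ with $v\in E$ is therefore non-negative. Hence $L_{\C H,E}(\alpha)\ge0$, and
\begin{equation}\label{pos}
 |\E\,\nu_{\C H}\,e(\alpha\cdot\Phi_E)\,b|\le L_{\C H,E}(\alpha)
\end{equation}
for every function $b$ with $|b|\le1$ that is independent of some $z_v$ with $v\in E$. Over finite fields this kind of positivity was exploited by Lovett \cite{lovett}.

\section{Multilinear exponential sums}\label{multi}

The aim of this section is to bound arbitrarily small moments of $L_{\C H,E}$. We begin with a real analogue of the lower bounds for log canonical thresholds in \cite{dFEM}.

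\begin{lem}\label{sublevel}
Uniformly in $\delta>0$ and in real $\gamma$ with $|\gamma|=1$, the set of $y\in\R^{(j-1)n}$ with $|y|\le2$ and $|\gamma\cdot\Phi_j(y,\cdot)|\le\delta$ has measure $O(\delta^{K/(4d)})$.
\end{lem}

\begin{proof}
We may suppose that $\delta\le1$ and, by compactness, that $\gamma$ is close to a fixed $\gamma_0$. Choose generic real coordinates $y=(y',y'')$ with $y'\in\R^K$, and $K$ generic real linear combinations $g_1,\ldots,g_K$ of the components of $\gamma\cdot\Phi_j(y,\cdot)$. By \eqref{rank}, for $\gamma=\gamma_0$ the forms $g_i(y',0)$ have no non-trivial common complex zero. Hence $\R[y']$ is a free module over the ring they generate, with a basis of $(j-1)^K$ monomials $b_i$. In other words, the products $b_ig_1^{a_1}\cdots g_K^{a_K}$, taken at $y''=0$, give a basis for the forms of each degree. In degrees up to $4dK$ this remains true for $\gamma$ near $\gamma_0$.

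Now fix $y''\ll1$, which changes the $g_i$ only by terms of lower degree in $y'$. Every polynomial $q(y')$ of degree at most $4(j-1)$ in each variable is then a linear combination of these products, with coefficients that are uniformly bounded linear functions of $q$. The number of products with $a_1+\ldots+a_K<K$ is
\[
 (j-1)^K\binom{2K-1}{K}<(4(j-1)+1)^K.
\]
So there is such a $q$, with largest coefficient of modulus $1$, whose expansion contains none of them. On the set in question we have $q(y')\ll\delta^K$.

It remains to observe that $\int_{y'\ll1}|q(y')|^{-1/(4d)}\D y'\ll1$. Indeed, for a polynomial in one variable of degree less than $4d$, with a coefficient of modulus $h$, the corresponding integral is $O(h^{-1/(4d)})$ by factorisation and H\"older's inequality. One applies this to each variable in turn.
\end{proof}

The next lemma takes the place of Davenport's shrinking lemma.

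\begin{lem}\label{shrink}
Let $E$ be the whole vertex set, let $|E|=j$, and suppose that $E\notin\C H$. Write $L(\alpha;P)$ for $L_{\C H,E}(\alpha)$.

\textup{(a)} If $1\le b\le P^{1/2}$ and $a$ is a product of $j$ positive integers not exceeding $b$, then
\[
 L(\alpha;P)\le L(a\alpha;P/b)+O(P^{-K/4}).
\]

\textup{(b)} With $Q(\beta)=\min\{P^j|\beta|,|\beta|^{-1}\}$ one has $L(\beta;P)\ll(1+Q(\beta))^{-cK}$.
\end{lem}

\begin{proof}
(a) We treat one vertex $v$ at a time, replacing $P_v$ by $P_v/b$ and $\alpha$ by $a_v\alpha$, where $1\le a_v\le b$. Fix the other variables. The edges through $v$ impose $N'\le2^dN$ linear conditions on $z_v$. If these are independent, then the factor $P_v^{N'}$ in $\nu_{\C H}$ cancels the power of $P_v$ in front of the last sum in \eqref{poisson}. That sum does not decrease under our replacement, since $a_v\Lambda^*\subset\Lambda^*$ and
\[
 (P_v/b)\|a_v\lambda-a_v\bar\eta\|\le P_v\|\lambda-\bar\eta\|.
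\]

Suppose instead that there is a non-trivial relation $\sum_{E'\ni v}\gamma_{E'}\cdot\Phi_{E'}=0$ among these linear forms in $z_v$. For fixed coefficients, let $E'$ be maximal with $\gamma_{E'}\ne0$. In the variables indexed by $E'\setminus\{v\}$, the term $\gamma_{E'}\cdot\Phi_{E'}$ has larger degree than all the others. By \eqref{rank} the relation therefore defines a variety of codimension at least $K$. On letting the coefficients vary, we obtain a variety of codimension at least $K-2^dN$. A variety of dimension $\kappa$ has $O(H^\kappa)$ integral points in any cube of side $H\ge1$, and all widths are $\gg P^{1/2}$. Since $\nu_{\C H}\ll P^{d2^dN}$, these terms contribute
\[
 \ll P^{d2^dN-(K-2^dN)/2}\ll P^{-K/4}
\]
before the replacement. After it they are non-negative, and (a) follows.

(b) By iterating (a) with $b=2$ we find that
\[
 L(\beta;P)\le L(2^{i'}\beta;H)+O(H^{-K/4})\qquad(H=2^{-i}P\ge2,\ 0\le i'\le ij).
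\]
Taking $H\asymp1$ gives $L(\beta;P)\ll1$, so we may suppose that $Q=Q(\beta)$ is large. As $Q\le P^{j/2}$, we can take $H\asymp Q^{1/j}$. Then $|\beta|\ll H^{-j}$ and $2^{ij}|\beta|\gg1$, so for a suitable $i'$ the vector $\gamma=2^{i'}\beta$ satisfies $|\gamma|\asymp H^{1/2-j}$. Removing the edges one by one with \eqref{pos}, and then applying \eqref{poisson} to one variable, we obtain
\[
 L(\gamma;H)\ll H^{d2^dN}\,\E_y\sum_{\lambda\in\Z^n}\exp\big(-\pi H_1^2\|\lambda-\gamma\cdot\Phi_j(y,\cdot)\|^2\big),
\]
where $H_1\asymp H$ and $y$ comprises the other $j-1$ variables.

Let $\epsilon>0$ be small. Up to an error smaller than any power of $H$, we may restrict to $|y|\le H^{1+\epsilon}$. Then $\gamma\cdot\Phi_j(y,\cdot)\ll H^{-1/3}$, so only $\lambda=0$ matters, and only when $|\gamma\cdot\Phi_j(y,\cdot)|\le H^{-1+\epsilon}$. The unit cube centred at such a $y$, dilated by $H^{-1-\epsilon}$, lies in the set of Lemma \ref{sublevel} for $\gamma/|\gamma|$ and some $\delta\ll H^{-1/3}$. Hence $L(\gamma;H)\ll H^{d2^dN-K/(13d)}$, which suffices.
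\end{proof}

To compare two frequencies we enlarge the hypergraph. Let $B$ be an ordered set of vertices that meets every edge of $\C H$, and fix the variables outside $B$. For a real multilinear form $g$ in $(z_v)_{v\in B}$ put
\[
 L_{\C H}[g]=\E_B\,\nu_{\C H}\,e(g)\ge0.
\]
For every $v\in B$ introduce a new vertex $v^*$, and let $B^*$ be the set of these. The hypergraph $\C H^*$ consists of the edges $E\in\C H$ and the edges $E^*$, where $E^*$ arises from $E$ on replacing the last vertex $v$ of $E\cap B$ by $v^*$. In $\C H^*$ the vertices $v$ and $v^*$ have widths $P_v/\sqrt2$ and $\sqrt2P_v$.

\begin{lem}\label{product}
Uniformly in $g$, $g'$ and the fixed variables, one has
\[
 L_{\C H}[g]\,L_{\C H}[g']\ll\E_{B\cup B^*}\,\nu_{\C H^*}\,e(g-g').
\]
\end{lem}

\begin{proof}
Write the product as a sum over two sets of variables $z$ and $z'$, with phase $g(z)-g'(z')$ and two copies of each equation. We go through the vertices of $B$ in order. When we reach $v$, the earlier $z'_w$ will have been replaced by $z_w$ in the phase and in all equations whose edge contains $v$ or a later vertex.

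Substitute $z'_v=z_v+z_{v^*}$ and apply \eqref{gauss}. If $v$ is the last vertex of $E\cap B$, then the two copies of the equation for $E$ are equivalent to $\Phi_E=\Phi_{E^*}=0$. Now fix everything except $z_v$. This variable runs over a coset of a lattice or over the empty set, with a translated Gaussian weight and an affine phase. By \eqref{poisson}, the modulus of the sum over $z_v$ is at most the sum obtained by deleting the translation and the terms independent of $z_v$, in the phase and in the equations involving $z_v$. This replaces $z'_v$ by $z_v$ wherever it still occurs. After the last vertex we arrive at the stated bound.
\end{proof}

\begin{lem}\label{moment}
Let $0<\tau\le1$, and suppose that no edge of $\C H$ contains the edge $E$. Then
\[
 \Pi_E\int L_{\C H,E}(\alpha)^\tau\D\alpha\ll1.
\]
In particular, $\E\,\nu_{\C G}\ll1$ for every hypergraph $\C G$.
\end{lem}

\begin{proof}
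The second statement is the case $\tau=1$ of the first, with $E$ a maximal edge of $\C G$ and $\C H=\C G\setminus\{E\}$. For the first we use induction on the largest size of an edge of $\C H\cup\{E\}$, and then on the number of edges.

Suppose that some edge of $\C H$ is not contained in $E$. Take a maximal such edge $E'$ and put $\C H'=\C H\setminus\{E'\}$. Detect $\Phi_{E'}=0$ by orthogonality. Since neither of $E$ and $E'$ contains the other, \eqref{pos} bounds the resulting integrand by both $L_{\C H',E}(\alpha)$ and $L_{\C H',E'}(\gamma)$. Thus
\begin{equation}\label{drop}
 L_{\C H,E}(\alpha)\le L_{\C H',E}(\alpha)^{1/2}\;\Pi_{E'}\int L_{\C H',E'}(\gamma)^{1/2}\D\gamma,
\end{equation}
and the inductive hypothesis applies to both factors.

We may therefore assume that all edges of $\C H$ are proper subsets of $E$, and discard the vertices outside $E$. Write $j=|E|$ and $L=L_{\C H,E}$. Lemma \ref{product} with $B=E$ gives $L(\alpha)L(\alpha+\beta)\ll L_{\C H^*,E}(\beta)$. Remove the starred edges one by one with \eqref{drop}. The integrals that occur involve only edges of size less than $j$, so by induction they contribute bounded factors. Lemma \ref{shrink}(b) now yields
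\[
 L(\alpha)L(\alpha+\beta)\ll(1+Q(\beta))^{-2cK}.
\]

We conclude by the repulsion argument of Rydin Myerson \cite{RM2}. Let $Q\ge1$ and let $C'$ be a large constant. If $L$ exceeds $C'Q^{-cK}$ at both $\alpha$ and $\alpha+\beta$, then $|\beta|<QP^{-j}$ or $|\beta|>1/Q$. Dividing the unit cube into $O(Q^{N_j})$ cubes of side at most $1/Q$, we see that the set where $L>C'Q^{-cK}$ has measure $O(Q^{2N_j}P^{-jN_j})$. Since $L\ll1$, summation over dyadic $Q$ completes the proof as soon as $c\tau K>2N$.
\end{proof}

\section{Weyl differencing}\label{weyl}

We now bound an exponential sum over a variety by a multilinear sum. Differencing relative to equations of lower degree is familiar over finite fields (see \cite{LZ}). Here an equation is detected by an integral only when its degree equals that of the phase. For the induction we need to carry the earlier differencing variables as parameters.

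Let $A$ be a set of vertices, let $\C G$ be a hypergraph on $A$, and let $l\ge1$ with $|A|+l\le d$. Let $\C C$ be a set of pairs $(I,a)$ with $I\subset A$, $1\le a\le l$ and $N_{|I|+a}>0$. Suppose that to each $h=(z_v)_{v\in A}$ the following are assigned, in an arbitrary manner: a point $x_0\in\R^n$, a real polynomial $\phi$ of degree at most $l$, and for each $(I,a)\in\C C$ a tuple $\B g_{I,a}$ of rational polynomials of degree at most $a$ with
\[
 \B g_{I,a}^{[a]}=\Phi_{|I|+a}\big((z_v)_{v\in I},\cdot,\ldots,\cdot\big).
\]
With $P_0$ a fixed multiple of $P$, put
\[
 S_h=\sum_{x\in\Z^n}\omega_{P_0}(x-x_0)\,e(\phi(x))\prod_{(I,a)\in\C C}P^{(|I|+a)N_{|I|+a}}\,1[\B g_{I,a}(x)=0].
\]
Finally, let $B$ be a set of $l$ new vertices, and let $\C H(\C C)$ consist of the edges $I\cup I'$ with $(I,a)\in\C C$, $I'\subset B$ and $|I'|=a$.

\begin{lem}\label{diff}
For suitable widths on $B$, depending only on $P_0$ and $l$, one has
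\[
 \E_A\,\nu_{\C G}|S_h|\ll\big(\E_A\,\nu_{\C G}\,L_{\C H(\C C)}[\phi^{[l]}]\big)^c\ll1,
\]
uniformly in the assigned data.
\end{lem}

\begin{proof}
The second inequality follows from Lemma \ref{moment}, and it allows us to decrease $c$ at will. For the first we use induction on $l$, and then on the number of pairs $(I,l)\in\C C$. If $l=1$, then $|S_h|\ll L_{\C H(\C C)}[\phi^{[1]}]$ by \eqref{poisson}. Let $l\ge2$.

Suppose first that $\C C$ contains no pair $(I,l)$. Let $v$ be the first vertex of $B$, expand $|S_h|^2$ as a sum over $x$ and $x+z_v$, and apply \eqref{gauss}. The equations become $\B g_{I,a}(x)=\Delta_{z_v}\B g_{I,a}(x)=0$. For $a\ge2$ the second of these belongs to the pair $(I\cup\{v\},a-1)$, which we add to $\C C$. For $a=1$ it reads $\Phi_{I\cup\{v\}}=0$, and we add the edge $I\cup\{v\}$ to $\C G$. We obtain data $\C C'$ and $\C G'$ on $A\cup\{v\}$, and sums $S'_{h,z_v}$ with phase $\Delta_{z_v}\phi$ of degree at most $l-1$. By Cauchy's inequality and Lemma \ref{moment},
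\[
 \big(\E_A\,\nu_{\C G}|S_h|\big)^2\ll\E_A\,\nu_{\C G}|S_h|^2\ll\E_{A\cup\{v\}}\,\nu_{\C G'}|S'_{h,z_v}|.
\]
Since $\C G'\cup\C H(\C C')=\C G\cup\C H(\C C)$, the inductive hypothesis gives the result.

Otherwise, choose $(I,l)\in\C C$ with $I$ maximal. Put $E=I\cup B$ and $\C H=\C H(\C C)\setminus\{E\}$. For each $h$ let $\gamma_h$ be a point at which the continuous periodic function $\gamma\mapsto L_{\C H}[\phi^{[l]}+\gamma\cdot\Phi_E]$ is largest, and set
\[
 \Theta(\beta)=\E_A\,\nu_{\C G}\,L_{\C H}[\phi^{[l]}+(\gamma_h+\beta)\cdot\Phi_E].
\]
If $q$ is a common denominator for the coefficients of $\B g=\B g_{I,l}$, then $1[\B g(x)=0]$ is the average, over integer vectors $b$ modulo $q$, of $\int e((b+\gamma_h+\beta)\cdot\B g(x))\D\beta$. Insert this into $S_h$. For each $\beta$ and $h$ select the $b$ giving the sum of largest modulus, and apply the inductive hypothesis. As $b\cdot\Phi_E$ takes integral values, we obtain
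\begin{align*}
 \E_A\,\nu_{\C G}|S_h|&\ll\Pi_E\int\Theta(\beta)^c\D\beta\\
 &\le\Big(\Pi_E\int\Theta(\beta)\D\beta\Big)^{c/2}\Big(\Pi_E\int\Theta(\beta)^{c/(2-c)}\D\beta\Big)^{1-c/2}.
\end{align*}
By orthogonality the first bracket equals $\E_A\,\nu_{\C G}L_{\C H(\C C)}[\phi^{[l]}]$. The choice of $\gamma_h$, Lemma \ref{product} and Cauchy's inequality give
\[
 \Theta(\beta)\ll\E_A\,\nu_{\C G}\big(\E_{B\cup B^*}\,\nu_{\C H^*}e(\beta\cdot\Phi_E)\big)^{1/2}\ll L_{\C G\cup\C H^*,E}(\beta)^{1/2}.
\]
Since $I$ is maximal, no edge of $\C G\cup\C H^*$ contains $E$. The second bracket is therefore bounded by Lemma \ref{moment}.
\end{proof}

\section{Major arcs dissection}\label{arcs}

Let $w$ be a smooth function of compact support on $\R^n$. Let $\chi=\prod_p\chi_p$, where now $\chi_p$ denotes a locally constant function on $\Z_p^n$, equal to $1$ for almost all $p$. Implicit constants may depend on $w$ and $\chi$. For a degree $j$ with $N_j>0$ put
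\[
 T(\alpha)=P^{-n}\sum_{x\in\Z^n}w(x/P)\chi(x)\,e(\alpha\cdot\B f_j(x))\prod_{i<j}P^{iN_i}\,1[\B f_i(x)=0].
\]
The major arcs $\F M(Q)$ consist of the points $a/q+\beta P^{-j}$ of $(\R/\Z)^{N_j}$ with $1\le q\le Q$ and $|\beta|\le Q$, and $\F m(Q)$ is their complement.

\begin{lem}\label{minor}
One has $T(\alpha)\ll1$, and there is a $\delta>0$ such that
\[
 P^{jN_j}\int_{\F m(Q)}|T(\alpha)|\D\alpha\ll Q^{-\delta}\qquad(1\le Q\le P^{1/2}).
\]
\end{lem}

\begin{proof}
Expand $w(y)\exp(\pi\|y\|^2)$ as a Fourier integral and $\chi$ as a finite Fourier series. This adds only linear terms to the phase. Lemma \ref{diff} with $A=\emptyset$ and $l=j$ then shows that $T(\alpha)\ll L(\alpha;P)^c\ll1$, with $L$ as in Lemma \ref{shrink}.

Let $\alpha\in\F m(Q)$ and $Q_0=Q^{1/(1+jN_j)}$. By Dirichlet's theorem there are $q\le Q_0^{N_j}$ and $a$ such that $\beta=q\alpha-a$ satisfies $|\beta|\le1/Q_0$. As $\alpha\notin\F M(Q)$, we also have $(P/q)^j|\beta|>Qq^{1-j}\ge Q_0$. The two parts of Lemma \ref{shrink} give
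\[
 L(\alpha;P)\le L(\beta;P/q)+O(P^{-K/4})\ll Q_0^{-1}.
\]
Hence $T(\alpha)\ll Q_0^{-c/2}L(\alpha;P)^{c/2}$, and Lemma \ref{moment} completes the proof.
\end{proof}

\begin{lem}\label{asymp}
Under the hypotheses of Proposition \ref{mixed} there are Radon measures $\mu_\infty$ on $\R^n$ and $\mu_p$ on $\Z_p^n$ such that, for all $w$ and $\chi$,
\[
 \lim_{P\to\infty}P^{D-n}\sum_{\B f(x)=0}w(x/P)\chi(x)=\mu_\infty(w)\prod_p\mu_p(\chi_p).
\]
They give positive mass to every neighbourhood of $\xi$ and $\xi_p$ respectively, and $\prod_p\mu_p(1)$ converges absolutely to a positive number.
\end{lem}

\begin{proof}
We impose the equations in order of increasing degree, starting from Lebesgue and Haar measure. We also maintain that, near $\xi$ and $\xi_p$, the measures are the Leray measures of the equations imposed so far (of their leading forms in the real case). Suppose that all this holds for the equations of degree less than $j$.

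For $\theta\in(\Q/\Z)^{N_j}$ write $\theta=\sum_p\theta_p$, where $\theta_p$ has $p$-power order. For fixed $\theta$ and $\beta$, the inductive hypothesis gives
\[
 \lim_{P\to\infty}T(\theta+\beta P^{-j})=\mu_\infty\big(w\,e(\beta\cdot\B f_j^\circ)\big)\prod_p\mu_p\big(\chi_p\,e(\theta_p\cdot\B f_j)\big).
\]
Call this $G(\theta,\beta)$. Apply dominated convergence on $\F M(Q)$ for fixed $Q$, and then let $Q\to\infty$. By Lemma \ref{minor} we obtain
\[
 \lim_{P\to\infty}P^{jN_j}\int T(\alpha)\D\alpha=\sum_\theta\int_{\R^{N_j}}G(\theta,\beta)\D\beta.
\]
The right-hand side converges absolutely, since $P^{jN_j}\int|T|\ll1$.

Taking $\chi=1$ and $\theta=0$, we see that
\[
 \mu'_\infty(w)=\int_{\R^{N_j}}\mu_\infty\big(w\,e(\beta\cdot\B f_j^\circ)\big)\D\beta
 =\lim_{\eta\to0+}\mu_\infty\big(w\,\eta^{-N_j}\exp(-\pi\|\B f_j^\circ\|^2/\eta^2)\big)
\]
converges absolutely for every $w$. Taking $w$ with $\mu_\infty(w)>0$, we see that the sum over $\theta$ converges absolutely for every $\chi$. It is therefore the absolutely convergent product of the factors
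\[
 \mu_p'(\chi_p)=\sum_{\theta_p}\mu_p\big(\chi_p\,e(\theta_p\cdot\B f_j)\big)
 =\lim_{i\to\infty}p^{iN_j}\mu_p\big(\chi_p\,1[\B f_j\equiv0\bmod p^i]\big).
\]
The two limit formulae show that $\mu'_\infty$ and $\mu_p'$ are positive functionals, and hence measures. Near $\xi$ and $\xi_p$ we may use $\B f^\circ$ and $\B f$ as part of a system of local coordinates, and the same formulae show that they are again the Leray measures there. In particular $\mu_p'(1)>0$ for all $p$, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mixed}]
Part (a) is immediate from Lemma \ref{asymp}. For (b), let $p\le P$ and $b\in[0,p)^n\cap\Z^n$. Apply Lemma \ref{diff} with $A=\emptyset$, $l=d$, $\phi=0$ and $P/p$ in place of $P$ to the polynomials $p^{-j}\B f_j(b+px)$. It shows that there are $O((P/p)^{n-D})$ zeros $x\ll P$ of $\B f$ in each residue class modulo $p$. Since $Z$ has $O(p^{n-D-2})$ points modulo $p$, the number of such zeros that lie in $Z$ modulo $p$ is $O(p^{-2}P^{n-D})$.

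By Lemma \ref{asymp}, the points of $\Z_p^n$ that reduce into $Z$ therefore have $\mu_p$-measure $O(p^{-2})$. For $p\notin\Sigma$ their complement contains $\xi_p$, so it has positive measure. Consequently there is a $c_1>0$, independent of $p_1$, such that for each $p_1$ and all large $P$ at least $c_1P^{n-D}$ zeros satisfy (a) and avoid $Z$ modulo all primes $p\le p_1$ outside $\Sigma$. The primes $p_1<p\le P$ exclude $O(P^{n-D}/p_1)$ of them.

Finally we use Ekedahl's sieve in the form of \cite[Theorem 3.3]{bhargava}. If $Z_\Q$ has codimension at least $\kappa\ge2$, then only $O(P^{n-\kappa+1})$ integer points $x\ll P$ lie in $Z$ modulo some prime $p>P$. Here this is $O(P^{n-D-1})$, and it suffices to take $p_1$ large.
\end{proof}

\section{Proof of Theorem \ref{free}}\label{fibres}

For $0\le k\le m$ let $Y_k$ be the variety of representations of $\bpsi(t_1,\ldots,t_k,0,\ldots,0)$ by $k$ vectors, and let $U_k$ be the open subset of free ones. Both $Y_0$ and $U_0$ are a point. With $k$ understood, let $\C P_j$ be the space of $R$-tuples of forms of degree $j$ in $t_1,\ldots,t_k$. Put $u_k=\dim\C P_{d-1}$, so that $u_0=0$ and $u_m=u$.

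The differential of the equations of $Y_k$ at $X$ is
\begin{equation}\label{tangent}
 (\B z_1,\ldots,\B z_k)\longmapsto t_1J_X(\B z_1)+\ldots+t_kJ_X(\B z_k)\in\C P_d.
\end{equation}
This is onto when $X$ is free, so $U_k$ is smooth. Write $X=(X',\B y)$ and $\B t=(\B t',t_k)$. Setting $t_k=0$ shows that $X'$ is free if $X$ is.

The fibre $W(X')$ of $Y_k$ over $X'\in Y_{k-1}$ is obtained by prescribing the $u_k$ coefficients of
\begin{equation}\label{fibre}
 \B F(X'\B t'+t_k\B y)-\B F(X'\B t').
\end{equation}
The coefficient of a monomial of degree $j$ in $t_k$ is a form of degree $j$ in $\B y$. Let $W^\circ(X')$ be the cone on which all these forms vanish. Their differential is $t_kJ_X$. Hence a point $\B y$ of either variety is non-singular, in the sense that the Jacobian has rank $u_k$, precisely when $(X',\B y)$ is free. In particular, $U_k\to U_{k-1}$ is a smooth morphism.

For linear spaces on smooth varieties the following lemma is essentially due to Starr \cite{starr}. The algebra in the proof is related to the regularity criterion of \cite{BS}.

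\begin{lem}\label{sard}
For all $X'$ in a dense open subset of $U_{k-1}$, the singular points of $W^\circ(X')$ form a set of dimension at most $\dim V+k-1$.
\end{lem}

\begin{proof}
Consider the variety of pairs $(X',\B y)$ with $X'\in U_{k-1}$ and $\B y$ a singular point of $W^\circ(X')$. Let $X=(X',\B y)$ be a general point on a component that dominates a component of $U_{k-1}$. It suffices to show that $\B y\in V+\langle\B x_1,\ldots,\B x_{k-1}\rangle$. By generic smoothness, every tangent vector $(\B z_1,\ldots,\B z_{k-1})$ to $U_{k-1}$ at $X'$ extends to a vector in the kernel of \eqref{tangent}.

Let $I$ be the image of $J_X$, and put
\[
 M=\C P_{d-1}/I\ne0,\qquad M'=\C P_d/(t_1I+\ldots+t_kI).
\]
Since $X'$ is free, we have $\C P_{d-1}=I+t_k\C P_{d-2}$, so multiplication by $t_k$ maps $M$ onto $M'$. This map is also injective. Indeed, suppose that $t_kg=\sum_it_iJ_X(\B z_i)$. Setting $t_k=0$ shows that $(\B z_1,\ldots,\B z_{k-1})$ is tangent to $U_{k-1}$. If $\B z_k'$ extends it to the kernel of \eqref{tangent}, then subtraction gives $g=J_X(\B z_k-\B z_k')\in I$.

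We can therefore define endomorphisms $T_i=t_k^{-1}t_i$ of $M$. Every element of $M$ is the class of some $t_kb$ with $b\in\C P_{d-2}$, and $T_i$ sends it to the class of $t_ib$. Thus $t_kT_iT_{i'}$ sends it to the class of $t_it_{i'}b$, which shows that the $T_i$ commute. Their transposes have a common eigenvector $\lambda\ne0$, with eigenvalues $\tau_i$ and $\tau_k=1$. As a functional on $\C P_{d-1}$ it satisfies $\lambda(t_ib)=\tau_i\lambda(t_kb)$ for all $b$. Applying this repeatedly to monomials, we find that $\lambda(g)=\gamma\cdot g(\bm\tau)$ for some non-zero $\gamma\in\CC^R$. Since $\lambda$ vanishes on $I$, we conclude that $\sum_\rho\gamma_\rho\nabla F^{(\rho)}(X\bm\tau)=0$. Hence $X\bm\tau\in V$, as required.
\end{proof}

Fix an integer $C_1\ge\max\{C_0,d^2+3\}$ and put $K_0=C_1Rm^{d-2}$. Over any field, we call $X'\in Y_{k-1}$ \emph{good} if it is free and the singular points of $W^\circ(X')$ form a set of dimension at most $s-u_k-K_0$.

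Let $X'$ be good. The $u_{k-1}$ linear forms in \eqref{fibre} are the components of $J_{X'}(\B y)$, so they are independent. After solving the linear equations we may describe $W(X')$ by a system $\B f$ of $N$ polynomials in $n$ variables, where
\[
 n=s-u_{k-1},\qquad N=u_k-u_{k-1}=\dim\C P_{d-2}\le Rm^{d-2}.
\]
The locus where the Jacobian of $\B f^\circ$ has rank less than $N$ is a cone, and the $N$ equations $\B f^\circ=0$ cut out from it the singular points of $W^\circ(X')$. Its dimension is therefore at most $n-K_0$. Thus $\B f$ has rank at least $K_0$.

By intersecting with the hyperplane at infinity, one sees that the homogenised system in $n+1$ variables also has rank at least $K_0$. As $K_0\ge N+3$, it defines a projective complete intersection of positive dimension that is non-singular in codimension one. Such a variety is connected and normal, hence geometrically irreducible. Its section at infinity has smaller dimension. So $W(X')$ is geometrically irreducible of dimension $s-u_k$, and its non-singular points are dense.

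Now assume \eqref{hyp} with $C\ge C_1+1$, and argue by induction on $k$. By Lemma \ref{sard}, the good points contain a dense open subset of $U_{k-1}$. The map $U_k\to U_{k-1}$ is open, and its fibres over good points are non-empty and irreducible. Hence $U_k$ is non-empty and geometrically irreducible.

Next we consider large primes. By the theorem of Ax and Kochen \cite{AK}, any $N$ forms of degree at most $d$ in more than $d^2N$ variables over $\Q_p$ have a non-trivial common zero, provided that $p$ is large in terms of $d$ and $N$. Let $X'\in U_{k-1}(\Q_p)$ be good. Restrict the homogenised system to a $K_0$-dimensional subspace that meets the locus where its Jacobian drops rank only at the origin. For $p>p_0(d,R,m)$ we obtain a non-singular zero. Recall that, over a local field, every neighbourhood of a non-singular point on an irreducible variety is Zariski dense. Thus $W(X')$ has a non-singular $\Q_p$-point. The same fact shows that $U_{k-1}(\Q_p)$ contains a good point if it is non-empty, so by induction $U_k(\Q_p)\ne\emptyset$ for $p>p_0$.

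Finally, let $\Sigma$ be a finite set of places containing $\infty$ and all $p\le p_0$, and let $(X_v',\B y_v)\in U_k(\Q_v)$ be given for $v\in\Sigma$. After a small perturbation, the $X_v'$ lie in a dense open set of good points. By induction there is a good $X'\in U_{k-1}(\Q)$ as close as we please to all $X'_v$. Since $U_k\to U_{k-1}$ is smooth, $W(X')$ has a non-singular $\Q_v$-point close to $\B y_v$ for each $v\in\Sigma$. We have just seen that it has non-singular points at all other places. Apply Proposition \ref{mixed}(a) to the homogenised system, with denominators cleared and with the $p$-adic zeros scaled to be integral. We obtain a rational point $\B y\in W(X')$ close to all $\B y_v$. Then $(X',\B y)\in U_k(\Q)$ is the required approximation, and Theorem \ref{free} is proved.

\section{Non-singular and integral representations}\label{last}

Let $\delta_k=ks-R\binom{k+d-1}{d}$ be the expected dimension of $Y_k$, so that $\delta_k-\delta_{k-1}=s-u_k$. Put $\sigma=s-\dim V-2u$. The next lemma is a version for systems of a result of Beheshti and Riedl \cite{BR} on hypersurfaces.

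\begin{lem}\label{nonfree}
If $\sigma\ge0$, then $\dim(Y_k\setminus U_k)<\delta_k-\sigma$ for all $k\le m$ and all $\bpsi$. In particular $\dim Y_k\le\delta_k$.
\end{lem}

\begin{proof}
We use induction on $k$. The failure of freeness is expressed by homogeneous equations in $X$. By intersecting with the hyperplane at infinity, we may therefore assume that $\bpsi=\B 0$.

For a non-zero functional $\lambda$ on $\C P_{d-1}$ let $Y(\lambda)$ be the cone of $X\in Y_k$ with $\lambda\circ J_X=0$. Its dimension is upper semicontinuous in $\lambda$, and is unchanged by invertible linear substitutions in $\B t$. Since powers of linear forms span the forms of degree $d-1$, we may assume that $\lambda$ does not vanish on $t_1^{d-1}\CC^R$. Replace $t_i$ by $\eta t_i$ for $i\ge2$ and let $\eta\to0$. Then $\lambda$ tends to a functional $\lambda_0(g)=\gamma\cdot g(1,0,\ldots,0)$ with $\gamma\ne0$. If $X\in Y(\lambda_0)$, then $\B x_1\in V$ and $(\B x_2,\ldots,\B x_k)\in Y_{k-1}$. Hence $\dim Y(\lambda)\le\dim V+\delta_{k-1}$ for every $\lambda$. As $\lambda$ runs over a projective space of dimension $u_k-1$, we obtain
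\[
 \dim(Y_k\setminus U_k)\le\dim V+\delta_{k-1}+u_k-1<\delta_k-\sigma.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{smooth}]
Every component of $Y_m$ has dimension at least $\delta_m$, so $U_m$ is dense in $Y_m$ by Lemma \ref{nonfree}. Every non-singular representation over a local field is therefore a limit of free ones, and Theorem \ref{free} applies.
\end{proof}

For integral solutions the fibres must be soluble over every $\Z_p$. We ensure this by keeping each partial solution away from a closed set modulo all large primes.

\begin{proof}[Proof of Theorem \ref{integral}]
Take $C=C_1+d+2$ and put
\[
 \kappa_k=u_k-u_{k-1}+(d+2)Rm^{d-3}.
\]
The hypothesis then says that $\sigma\ge K_0+\kappa_1+\ldots+\kappa_m$. Let $Z_m=Y_m\setminus U_m$. Given $Z_k$, call $X'\in Y_{k-1}$ \emph{admissible} if it is good and the fibre of $Z_k$ over it has dimension at most $s-u_k-\kappa_k$. Let $Z_{k-1}$ be the Zariski closure of the set of complex points that are not admissible. These varieties are defined over $\Q$, and $Z_k$ contains $Y_k\setminus U_k$.

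The pairs $(X',\B y)$ with $\B y$ singular on $W^\circ(X')$ are the non-free representations, by $k$ vectors, of a system independent of $t_k$. By Lemma \ref{nonfree}, the points of $Y_{k-1}$ that are not good therefore form a set of dimension less than $\delta_{k-1}-\sigma+K_0$. Those with too large a fibre in $Z_k$ form a set of dimension at most $\dim Z_k-(s-u_k-\kappa_k)$. By descending induction,
\[
 \dim Z_k<\delta_k-\sigma+K_0+\kappa_{k+1}+\ldots+\kappa_m\le\delta_k.
\]
So $Z_k$ is nowhere dense in $Y_k$, and $Z_0$ is empty.

Extend each $Z_k$ to a scheme over $\Z$ by taking its closure. Admissibility is a constructible condition. Hence, for all $p$ outside a finite set $\Sigma$, every $\mathbb F_p$-point $X'$ of $Y_{k-1}\setminus Z_{k-1}$ is admissible. Then $W(X')$ is geometrically irreducible and meets $Z_k$ in a proper subvariety, and both have bounded degree. After enlarging $\Sigma$, the Lang--Weil estimate provides an $\mathbb F_p$-point of $W(X')$ outside $Z_k$, and this point is non-singular. We also include in $\Sigma$ the primes at which we wish to approximate.

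After a small perturbation, we may assume for $p\in\Sigma$ and all $k$ that the first $k$ columns of $X_p$ lie outside $Z_k(\Q_p)$. Likewise we may assume that the real representation $(\bm\xi_1,\ldots,\bm\xi_m)$ of $\B 0$ is free. We show by induction on $k$ that there are points $(\B x_1,\ldots,\B x_k)\in Y_k(\Z)$ with the following properties:
\begin{enumerate}
\item[(i)] they are arbitrarily close to the first $k$ columns of $X_p$ for $p\in\Sigma$;
\item[(ii)] they lie outside $Z_k$ modulo every $p\notin\Sigma$;
\item[(iii)] for suitable $P_i>0$, the vectors $\B x_i/P_i$ are arbitrarily close to $\bm\xi_i$.
\end{enumerate}

Let $X'$ be such a point for $k-1$. By (ii) it is admissible over $\Q$. For $p\in\Sigma$, the implicit function theorem gives a non-singular $\Z_p$-point of $W(X')$ close to the $k$-th column of $X_p$. For $p\notin\Sigma$, Hensel's lemma gives one that lies outside $Z_k$ modulo $p$. Rescaling the columns of $X'$ does not change $W^\circ(X')$, so by (iii) this cone has a non-singular real point close to $\bm\xi_k$.

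The linear equations of $W(X')$ are soluble over every $\Z_p$, and hence over $\Z$. A parametrisation of their integral solutions by $\Z^n$ also parametrises their solutions over each $\Z_p$. It turns the remaining equations into an integral system $\B f$ of rank at least $K_0\ge C_0N$. At most $Rm^{d-3}$ of these equations have degree greater than $2$, so $D\le2N+dRm^{d-3}$. The fibre of $Z_k$ has codimension at least $N+\kappa_k\ge D+2$ in $\mathbb A^n_\Q$. Proposition \ref{mixed}(b) now supplies $\B x_k$, and the case $k=m$ is the theorem.
\end{proof}

We close with what remains open. For general $\B F$ one expects the Hasse principle and weak approximation for linear spaces throughout the Fano range $s>s_0$ of \eqref{fano}, apart from possible Brauer--Manin obstructions. Theorem \ref{free} misses this by $O_d(Rm^{d-2})$ variables. The main term for the last fibre in Lemma \ref{asymp} has order $P^{n-D}=P^{s-s_0}$, so to close the gap by this route one would have to solve about $N$ quadratic equations in about $2N$ variables. The factors $2$ and $3$ in Theorems \ref{smooth} and \ref{integral} come from Lemma \ref{nonfree} and from the sieve. We see no reason for them to be necessary, but have not been able to remove them.

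\end{document}
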